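\documentclass[12pt,reqno,a4paper]{amsart}
\usepackage{fullpage,amsmath,amssymb}
\usepackage[T1]{fontenc}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\renewcommand{\epsilon}{\varepsilon}
\def\Id{\text{\rm Id}}
\def\Z{\mathbb{Z}}
\def\R{\mathbb{R}}
\def\T{\mathbb{T}}
\def\Aut{\operatorname{Aut}}
\def\Diff{\operatorname{Diff}^2_\omega(M)}
\def\loc{\mathrm{loc}}

\begin{document}

\title{Rigidity of Oseledets splittings for area-preserving surface diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the stable Oseledets direction of a $C^2$ area-preserving diffeomorphism of a closed surface determines the diffeomorphism, up to iterates, on each mixing component with nonzero Lyapunov exponents. More precisely, the area-preserving diffeomorphisms that preserve this measurable line field act on the component as a virtually cyclic group, unless the surface is a torus and the action is measurably affine. No uniform hyperbolicity or analyticity is assumed. We deduce a Tits alternative for groups containing an ergodic element of positive metric entropy. We also show that, with respect to area, the stable direction of a random composition depends on the random sequence unless the acting group is virtually metabelian.
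\end{abstract}

\maketitle

\section{Introduction}
The multiplicative ergodic theorem of Oseledets~\cite{O} attaches two kinds of data to a smooth dynamical system: its Lyapunov exponents and a measurable splitting of the tangent bundle. The basic example is an area-preserving map of a surface. Throughout the paper, $M$ is a closed connected oriented surface, $\omega$ is a smooth area form of total mass one, $m$ is the associated measure, and $\Diff$ is the group of $C^2$ diffeomorphisms preserving $\omega$. At almost every point where the exponents of $f\in\Diff$ are nonzero, the Oseledets splitting consists of two lines,
\[
T_xM=E^s_f(x)\oplus E^u_f(x).
\]
The set of these points was described by Pesin.

\begin{theorem}[\cite{P}]\label{pesin}
Up to a null set, the points at which $f\in\Diff$ has nonzero exponents form a finite or countable disjoint union of sets $\Lambda$ of positive area. Each $\Lambda$ is invariant under an iterate of $f$, and this iterate is Bernoulli on $\Lambda$. There is at least one such set if and only if the metric entropy $h_m(f)$ is positive.
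\end{theorem}

We call these sets the \emph{components} of $f$. They are the same for all nonzero iterates of $f$.

In general the splitting is discontinuous, but it is H\"older continuous on compact sets of almost full measure. This is due to Brin~\cite{B}. It was extended to invertible H\"older cocycles by Ara\'ujo, Bufetov and Filip~\cite{ABF}, and to semi-invertible and compact operator cocycles by Dragi\v cevi\'c and Froyland~\cite{DF}. Such results bound the variation of the subspaces in terms of the dynamics. Here we consider the inverse problem: how much of the dynamics can be recovered from an Oseledets subspace?

Questions of this kind have been answered in the presence of a rigid ambient structure. The stabilizer of the stable foliation of a pseudo-Anosov mapping class is virtually cyclic, a fact which underlies the Tits alternative for mapping class groups~\cite{Mc}. There are analogous results for rational maps~\cite{Le,LP} and for polynomial automorphisms of $\mathbb C^2$~\cite{La,D}. Less is known for smooth maps. Katok~\cite{K2} studied the centralizer of a surface diffeomorphism of positive entropy (see also~\cite{FH}). Hurtado and Xue~\cite{HX} showed that a group of surface diffeomorphisms with an Anosov element either contains a nonabelian free group or virtually preserves one of the two invariant foliations. They also classified certain solvable actions with an Anosov element, and noted that they could not dispense with the Anosov assumption. Without that assumption one is left with an invariant line field which is only measurable. The same object is the exceptional case in the measure rigidity theorem of Brown and Rodriguez Hertz~\cite{BRH}. For automorphisms of projective surfaces, Cantat and Dujardin~\cite{CD} treated it by means of closed positive currents and Hodge theory.

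We determine the symmetries of this line field for an arbitrary $f\in\Diff$ and an arbitrary component $\Lambda$. Let
\[
G(f,\Lambda)=\{g\in\Diff:\ g(\Lambda)=\Lambda\ \text{and}\ Dg(E^s_f(x))=E^s_f(gx)\ \text{for a.e. } x\in\Lambda\},
\]
where two diffeomorphisms are identified if they agree almost everywhere on $\Lambda$. Our main result, Theorem~\ref{main}, states that \emph{an iterate of $f$ generates a subgroup of finite index in $G(f,\Lambda)$, unless $M$ is a torus and the action of $G(f,\Lambda)$ is measurably conjugate to an affine action on $\T^2$}. In particular, on any other surface, two diffeomorphisms with the same stable direction on a component have a common iterate there. The exception is necessary, because a hyperbolic toral automorphism shares its stable direction with all of its conjugates by translations. The restriction to $\Lambda$ is necessary too, because $f$ can be modified freely inside an elliptic island. In the exceptional case our conjugacy is measurable, and differentiable along almost every stable and unstable manifold; we do not prove that it is a diffeomorphism.

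The difficulty is that an element $g$ of $G(f,\Lambda)$ satisfies no algebraic relation with $f$, and that the stable manifolds need not form a foliation on any open set. We renormalize $g$ by the dynamics. The maps $f^pgf^{-n}$ with $n\to\infty$ accumulate on measurable symmetries of \emph{both} Pesin laminations, and these lie in a locally compact group (Section~\ref{sZ}). We then show that a symmetry whose conjugates by $f^n$ stay near the identity slides each stable manifold along itself (Section~\ref{sP}). If the group is discrete, this gives finite index. If it is not, we obtain a transitive action of $\R^2$ (Section~\ref{sM}). The renormalization is in the spirit of Levin's work on symmetries of Julia sets~\cite{Le}, and the use of the flow along stable manifolds is inspired by Ratner's rigidity theorem for horocycle flows~\cite{R}.

Section~\ref{sA} contains two applications. The first is a Tits alternative. Franks and Handel~\cite{FH} conjectured that a finitely generated group of real-analytic area-preserving surface diffeomorphisms is virtually solvable or contains a nonabelian free group. We prove this alternative in class $C^2$, without finite generation, for every group that contains an ergodic element of positive metric entropy. More generally, a group without nonabelian free subgroups acts as a virtually cyclic or affine group on each component of each of its elements, after passing to a subgroup of finite index (Theorem~\ref{tits}).

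The second concerns random compositions of area-preserving maps, a standard model of a time-dependent incompressible flow. One motivation in~\cite{DF} is to bound from above the dependence of Oseledets subspaces on the random environment. To apply~\cite{BRH} one needs the opposite information, namely that the stable direction does depend on the environment. Theorem~\ref{random} shows that, for an ergodic component of area with nonzero exponents, this can fail only if the action is virtually abelian or, on the torus, virtually metabelian.

\section{Stable manifolds and their affine parameters}\label{sW}
Until Section~\ref{sA} we fix $f\in\Diff$ and a component $\Lambda$, and we write $G=G(f,\Lambda)$. Passing to an iterate, we assume that $f(\Lambda)=\Lambda$. The exponents on $\Lambda$ are denoted by $\pm\chi$, with $\chi>0$. Equalities and inclusions between measurable sets are understood up to null sets. A point, or the stable or unstable manifold through it, is \emph{typical} if it avoids a null set, which we enlarge countably many times. Curves are said to converge if they converge in $C^1$ on compact sets of parameters, unless stated otherwise.

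Let $Y$ be the set of pairs $y=(x,v)$ with $x\in\Lambda$ and $v\in E^s(x)\setminus\{0\}$. We call $x$ the \emph{base point} of $y$ and put $|y|=\lVert v\rVert$. We denote by $v^*$ the vector in $E^u(x)$ with $\omega(v,v^*)=1$.

We use the following standard facts and their counterparts for $f^{-1}$. See~\cite{BP} for (P1) and (P3), \cite{KK} and~\cite{LY} for (P2), and~\cite{P,LY} for (P4).

\begin{enumerate}
\item[(P1)] For typical $x$, the stable manifold $W^s(x)$ is an injectively immersed line. There are compact sets of typical points, called \emph{blocks}, of measure arbitrarily close to $m(\Lambda)$, on which Lyapunov charts and local manifolds $W^s_\loc(x)$, $W^u_\loc(x)$ have uniform size. On a block, the splitting is H\"older continuous and the local manifolds vary continuously in $C^1$. Compact arcs of $W^s(x)$ contract exponentially under $f^n$, and are contained in $W^s_\loc(f^nx)$ after $n$ steps if $n$ is a large return time to a block.

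\item[(P2)] For $y=(x,v)$ there is a unique parametrization $\sigma_y\colon\R\to W^s(x)$ with $\sigma_y(0)=x$, $\sigma_y'(0)=v$ and
\[
\lim_{n\to\infty}\lVert Df^n\sigma_y'(s)\rVert/\lVert Df^nv\rVert=1\quad\text{for all } s.
\]
Thus $f\circ\sigma_y=\sigma_{(fx,Dfv)}$, and any two such parametrizations of one manifold differ by an affine map. We write $\tau_y$ for the analogous parametrization of $W^u(x)$ with $\tau_y'(0)=v^*$. Over a block, these curves depend continuously on $y$ and have locally uniformly H\"older derivatives. There are measurable partitions into stable arcs, with atoms increasing to whole stable manifolds, whose conditional measures are normalized restrictions of $(\sigma_y)_*\mathrm{Leb}$.

\item[(P3)] Stable holonomy $c_1(t)\mapsto c_2(\tilde t)$ between transverse crossings with two $C^1$ curves is absolutely continuous, with Jacobian $\lim_n\lVert Df^nc_1'(t)\rVert/\lVert Df^nc_2'(\tilde t)\rVert$. If $c_1(t)=\sigma_y(s_1)$ and $c_2(\tilde t)=\sigma_y(s_2)$, then (P2) and the invariance of $\omega$ turn this into
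\begin{equation}\label{jac}
\bigg|\frac{d\tilde t}{dt}\bigg|=\bigg|\frac{\omega(\sigma_y'(s_1),c_1'(t))}{\omega(\sigma_y'(s_2),c_2'(\tilde t))}\bigg|.
\end{equation}

\item[(P4)] A measurable function on $\Lambda$ which is constant along stable manifolds is constant almost everywhere.
\end{enumerate}

On surfaces, the stable holonomy on a block is in fact Lipschitz. This is known (compare~\cite{PS}), and its use in arguments of Sard type goes back to~\cite{RRTU}. We include the short proof.

\begin{lemma}\label{lip}
Every point of a block has open neighbourhoods $O'\Subset O$ and a bi-Lipschitz homeomorphism of $O$ onto a rectangle which sends $O\cap W^s_\loc(x)$ onto a full horizontal segment, for all points $x\in O'$ of the block.
\end{lemma}

\begin{proof}
In smooth coordinates adapted to the splitting at the given point, the local stable manifolds of nearby points of the block are graphs over a fixed small interval. Any two are disjoint or equal. It suffices to show that two vertical segments $J,J'$ joining the graphs of $x$ and $x'$ have uniformly comparable lengths. Indeed, one then interpolates linearly between the graphs and extends by vertical translation.

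Iterate $J$ and $J'$ in the Lyapunov charts of $x$ until the first time $n$ at which one of them has length at least $e^{-\chi n/2}$. If $O'$ is small, then $n$ is large and the segments stay in the charts up to this time. Their points and tangent directions approach $f^jx$ and $E^u(f^jx)$ exponentially in $j\le n$, so $f^n$ expands $J$ and $J'$ by comparable factors. The curves $f^nJ$ and $f^nJ'$ are graphs of small slope over the unstable axis, and their corresponding endpoints are at distance $O(e^{-3\chi n/4})$. Hence they have comparable lengths, and so do $J$ and $J'$.
\end{proof}

\begin{lemma}\label{sard}
\begin{enumerate}
\item If $N$ is a subset of zero length of a $C^1$ curve, then $W^s(x)\cap N=\emptyset$ for a.e.\ $x\in\Lambda$.
\item If $A\subset\Lambda$ has positive area, then for typical $y$ the set $\sigma_y^{-1}(A)$ is unbounded above and below.
\end{enumerate}
\end{lemma}

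\begin{proof}
In each chart of Lemma~\ref{lip}, the heights of the points of $f^n(N)$ form a null set. Together with (P1) this gives the first assertion. For the second, $\sigma_y^{-1}(A)$ has positive measure by (P4). Its essential infimum and supremum, if one of them is finite, select measurably a set of one or two points on the stable manifold. By (P4) this set does not depend on the manifold. This is absurd, because a stable manifold has zero area.
\end{proof}

In particular, given a typical unstable manifold, almost every stable manifold meets it only at typical points, and hence only transversally. The same holds with the two families exchanged. We next show that the line field determines the stable manifolds.

\begin{lemma}\label{leaves}
Let $\Lambda'$ be a component of $h\in\Diff$. Suppose that $m(\Lambda\cap\Lambda')>0$ and that $E^s_f=E^s_h$ a.e.\ on $\Lambda\cap\Lambda'$. Then $\Lambda=\Lambda'$, and $f$ and $h$ have the same stable manifolds and the same parametrizations $\sigma_y$ almost everywhere.
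\end{lemma}

\begin{proof}
Take a chart as in Lemma~\ref{lip}, with height function $\phi$, and a compact subset of the block inside $O'$. Let $C$ be the set of heights of its points, and put $F(t)=\mathrm{Leb}(C\cap(-\infty,t])$. By (P2) and Fubini's theorem, $\phi^{-1}(C)\subset\Lambda$ up to a null set. Countably many such charts suffice below.

Let $x\in\Lambda\cap\Lambda'$ be typical, let $c$ parametrize $W^s_h(x)$, and let $n\ge0$. At almost every parameter for which $f^n\circ c$ lies in $\phi^{-1}(C)$, this curve is tangent to $E^s_f$, that is, to a level curve of $\phi$. Therefore the locally Lipschitz function $F\circ\phi\circ f^n\circ c$ has zero derivative almost everywhere, and it is constant on each interval of its domain. Suppose that $f^nx$ belongs to the chosen compact set. Since $x$ is typical, $\phi(f^nx)$ is a density point of $C$, so $F$ takes the value $F(\phi(f^nx))$ only once. Hence every arc of $f^n\circ c$ in $O$ that meets $W^s_\loc(f^nx)$ is contained in it.

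By (P1), it follows that whenever $c(\theta)\in W^s_f(x)$, the curve $c$ runs along $W^s_f(x)$ for parameters near $\theta$. Consider the maximal open interval of such parameters that contains the parameter of $x$. Suppose that it has a finite endpoint. As this endpoint is approached, $c$ cannot converge within $W^s_f(x)$, by maximality. So it runs through an entire half of $W^s_f(x)$, and this half converges to a point of $M$. This contradicts Lemma~\ref{sard}. Thus $W^s_h(x)\subset W^s_f(x)$, and equality holds by symmetry.

Now (P2) and (P4), for $f$ and for $h$, give $\Lambda=\Lambda\cap\Lambda'=\Lambda'$. Finally, take the joins of the partitions in (P2) for $f$ and for $h$. Their atoms increase to whole stable manifolds, and their conditional measures are proportional to Lebesgue measure in both parametrizations. Hence the parametrizations agree.
\end{proof}

The group $G$ acts faithfully on $Y$ by $g(x,v)=(gx,Dgv)$. Applying Lemma~\ref{leaves} to $h=gfg^{-1}$, we obtain
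\begin{equation}\label{aff}
g\circ\sigma_y=\sigma_{gy}\quad\text{for $g\in G$ and typical $y$.}
\end{equation}

The last lemma of this section is the inclination lemma with control of the parameter.

\begin{lemma}\label{incl}
Let $x_j$ and $f^{n_j}x_j$ belong to a fixed block, with $n_j\to\infty$ and $f^{n_j}x_j\to x$. Let $c_j\colon[-1,1]\to M$ be curves with uniformly H\"older derivatives and with speeds bounded away from $0$ and $\infty$. Suppose that $c_j$ crosses $W^s_\loc(x_j)$ at $c_j(0)$, at an angle bounded away from zero. Then for each $y$ with base point $x$ there are numbers $r_j\to0$ such that the curves $t\mapsto f^{n_j}c_j(r_jt)$ converge to $\tau_y$.
\end{lemma}

\begin{proof}
Iterate $c_j$ in the Lyapunov charts of $x_j$, keeping only the piece through the image of $c_j(0)$. By the graph transform, after a bounded time this piece is a graph over the unstable axis, with derivative of bounded H\"older norm. From then on it approaches the local unstable manifold exponentially in $C^1$. Fix a compact arc $I\subset W^u(x)$ around $x$. Applying the above at time $n_j-i$, with $i$ large and fixed, we find arcs $I_j$ of $f^{n_j}c_j$ around $f^{n_j}c_j(0)$ that converge to $I$. Moreover, $f^{-n}I_j$ has length $O(e^{-\chi n/2})$ for $0\le n\le n_j$.

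The constants of the chart at time $n_j-n$ are $O(e^{\epsilon n})$, with $\epsilon$ as small as we like compared with $\chi$. Summing the distortion over the times before $n_j-n$, we see that on $f^{-n}I_j$ the speed of $f^{n_j-n}c_j$ is constant up to a factor $1+O(e^{-\theta n})+o(1)$ as $j\to\infty$, for some $\theta>0$. By (P2), the speed of $f^{-n}\tau_y$ on $f^{-n}I$ is also constant up to a factor tending to one. Letting first $j$ and then $n$ tend to infinity, we conclude that after a linear rescaling the parametrizations of $I_j$ converge to that of $I$.
\end{proof}

\section{A locally compact group of symmetries}\label{sZ}
We equip $Y$ with the infinite measure $\mu=m\otimes dv/\lVert v\rVert$. Let $\Aut(Y)$ be the group of automorphisms of $(Y,\mu)$. It acts isometrically on $L^1(Y)$ by pushing densities forward, and it is a Polish group for the strong operator topology. If $k_j\to k$ in $\Aut(Y)$ and $F$ is a measurable map from $Y$ to a separable metric space, then $F\circ k_j\to F\circ k$ in measure. Here and below, convergence in measure on $Y$ refers to subsets of finite measure. We regard $G$ as a subgroup of $\Aut(Y)$.

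For $r\in\R^*$ and $s,t\in\R$, define
\[
a_r(x,v)=(x,rv),\qquad \alpha_s(y)=(\sigma_y(s),\sigma_y'(s)),\qquad \beta_t(y)=(\tau_y(t),v_t),\quad v_t^*=\tau_y'(t).
\]
In an affine coordinate on a stable manifold, $\alpha_s$ is the map $(\xi,\eta)\mapsto(\xi+s\eta,\eta)$. So it preserves $\mu$ by (P2), and the same holds for $\beta_t$. The flows $\alpha$ and $\beta$ commute with $f$ and satisfy
\begin{equation}\label{rel}
\alpha_sa_r=a_r\alpha_{rs},\qquad \beta_ta_r=a_r\beta_{t/r}.
\end{equation}
By~\eqref{aff}, every element of $G$ commutes with $a$ and $\alpha$. Any element of $\Aut(Y)$ that commutes with $a$ induces an automorphism of $(\Lambda,m)$, which we denote by the same letter.

The set $\{y:\ |y|>1\ge\sup_{n\ge1}|f^ny|\}$ is a fundamental domain for $f$. It has finite measure because $Df^{-1}$ is bounded. Hence $X=Y/\langle f\rangle$ is a finite measure space. The action $a$ of $\R^*$ on $X$ is ergodic, since $f$ is ergodic on $\Lambda$.

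We record the geometry seen from a point $y$ in an operator. Let $Q=\R^*\times\R\times\R$, with the measure $dr\,ds\,dt/|r|$, and set
\[
\Theta_y(r,s,t)=a_r\alpha_s\beta_t(y).
\]
For typical $y$, the map $\Theta_y$ pushes absolutely continuous measures on $Q$ to absolutely continuous measures on $Y$, by (P2) and Lemma~\ref{lip}. It therefore defines an operator $T_y\colon L^1(Q)\to L^1(Y)$ of norm one, and $T_{fy}=fT_y$.

The range of $T_y$ is dense. Indeed, if $\Psi>0$, then $\{T_y\Psi>0\}$ is invariant under $a$ and $\alpha$, so it is all of $Y$ by (P4). A function $F\in L^\infty(Y)$ that annihilates the range satisfies $F\circ\Theta_y=0$ a.e., and therefore vanishes on this set.

Choose a dense sequence $(\Psi_i)$ in the unit ball of $L^1(Q)$, and put
\[
d(T,T')=\sum_i2^{-i}\lVert (T-T')\Psi_i\rVert_{L^1}.
\]
This metrizes the strong topology on operators of norm at most one. The next lemma says that an element of $G$ asymptotically commutes with $\beta$ as well.

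\begin{lemma}\label{ac}
Let $g\in G$. For a.e.\ $x\in\Lambda$, we have $d(gT_y,T_{gy})\to0$ as $|y|\to\infty$ with base point $x$.
\end{lemma}

\begin{proof}
We may assume that $gx$ lies in a block $P$ and that $x$ is a density point of $g^{-1}P$ in $W^u(x)$. Write $gy=(gx,w)$ and $c=g\circ\tau_y$, and fix $R>0$. As $|y|\to\infty$, the measure of $I_y=\{t\in[-R,R]:c(t)\in P\}$ tends to $2R$.

The curves $c$ and $\tau_{gy}$ pass through $gx$ with speeds of order $\lVert w\rVert^{-1}$. On bounded intervals their velocities are constant up to $o(\lVert w\rVert^{-1})$, and
\[
\omega(w,c'(0))=\omega(w,\tau_{gy}'(0))=1.
\]
For $t\in I_y$, the curve $W^s_\loc(c(t))$ is $C^1$-close to $W^s_\loc(gx)$. It therefore meets $W^u_\loc(gx)$ at a point $\tau_{gy}(\tilde t)$, at distance $O(\lVert w\rVert^{-1})$ from $c(t)$, with $\tilde t-t\to0$. So for a.e.\ $t\in I_y$ we can write
\[
g\beta_t(y)=a_{\kappa}\alpha_{\eta}\beta_{\tilde t}(gy).
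\]
The stable vectors of $g\beta_t(y)$ and $\beta_{\tilde t}(gy)$ are both equal to $w+o(\lVert w\rVert)$. Hence $\kappa\to1$ and $\eta\to0$, uniformly in $t$. The map $t\mapsto\tilde t$ is injective, and its Jacobian is $1/\kappa$ by~\eqref{jac}.

Since $g$ commutes with $a$ and $\alpha$, relation~\eqref{rel} gives
\[
g\circ\Theta_y=\Theta_{gy}\circ H_y\quad\text{on }\{t\in I_y\},\qquad H_y(r,s,t)=(\kappa r,\kappa s+\eta,\tilde t).
\]
The map $H_y$ is injective and measure-preserving, and it tends to the identity uniformly on compact sets. Let $\Psi$ be continuous with compact support in $\{|t|<R\}$. Then $\Psi1_{\{t\in I_y\}}$ and its image under $H_y$ both tend to $\Psi$ in $L^1(Q)$. Thus $\lVert gT_y\Psi-T_{gy}\Psi\rVert_{L^1}\to0$, and the lemma follows by density.
\end{proof}

By Lusin's theorem there is a compact set $K\subset Y$ of typical points, lying over a block, on which $y\mapsto T_y$ is continuous. We choose it so that $a_{-1}K=K$ and so that its image fills more than half of $X$.

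\begin{lemma}\label{cpt}
Let $k_j\in\Aut(Y)$ and $y_j,z_j\in K$ satisfy $d(k_jT_{y_j},T_{z_j})\to0$. Then $(k_j)$ has a subsequence that converges in $\Aut(Y)$.
\end{lemma}

\begin{proof}
Along a subsequence, $y_j\to y$ and $z_j\to z$ in $K$. Then $k_jT_y\to T_z$ and $k_j^{-1}T_z\to T_y$ strongly. The ranges of $T_y$ and $T_z$ are dense, so $k_j$ and $k_j^{-1}$ converge strongly on $L^1(Y)$. The limits are mutually inverse isometries that send indicator functions to indicator functions. Hence they come from an automorphism.
\end{proof}

For $k_j\in G$ and $\varphi\in\Aut(Y)$, we write $k_j\Rightarrow\varphi$ if $k_j\to\varphi$ in $\Aut(Y)$ and, in addition, $k_j\circ\tau_y\to\tau_{\varphi y}$ in measure with respect to $y$. In the second condition, curves carry the topology of locally uniform convergence. Let $Z$ be the set of $\varphi\in\Aut(Y)$ such that both $\varphi$ and $\varphi^{-1}$ are limits of this kind. Note that $Y$, $G$ and $Z$ do not change when $f$ is replaced by a positive iterate.

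\begin{theorem}\label{group}
\begin{enumerate}
\item $Z$ is a closed subgroup of $\Aut(Y)$ containing $f$. Its elements commute with $a$, $\alpha$ and $\beta$.
\item $Z$ is locally compact. If it is discrete, then $\langle f\rangle$ has finite index in $Z$.
\item Let $g\in G$ and $k_j=f^{p_j}gf^{-n_j}$, with $n_j\to\infty$. If $k_j\to\varphi$ in $\Aut(Y)$, then $k_j\Rightarrow\varphi$ and $\varphi\in Z$.
\item For each $g\in G$, some sequence of this form converges. Every sequence of this form with $\inf_j\mu(k_jK\cap K)>0$ has a convergent subsequence.
\end{enumerate}
\end{theorem}

\begin{proof}
\quad

\textsl{Step 1 -- The group structure:}
Suppose that $k_i\Rightarrow\varphi$ and $k_j'\Rightarrow\varphi'$. Since $k_i$ is continuous, $k_ik_j'\circ\tau_y\to k_i\circ\tau_{\varphi'y}$ in measure as $j\to\infty$. The latter curves tend to $\tau_{\varphi\varphi'y}$ as $i\to\infty$. A diagonal argument shows that $Z$ is a group. Another diagonal argument shows that it is closed, because $\varphi_j\to\varphi$ implies $\tau_{\varphi_jy}\to\tau_{\varphi y}$ in measure. Clearly $f\in Z$.

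An element $\varphi\in Z$ commutes with $a$ and $\alpha$, being a limit of elements of $G$. The base point of $k_j\beta_t(y)$ is $k_j\tau_y(t)$, so in the limit $\varphi(\tau_y(t))=\tau_{\varphi y}(t)$ for each $t$ and a.e.\ $y$. Consequently
\[
\tau_{\varphi\beta_ty}(t')=\varphi(\tau_y(t+t'))=\tau_{\beta_t\varphi y}(t')
\]
for all rational $t'$, and hence $\varphi\beta_t=\beta_t\varphi$.

\textsl{Step 2 -- Local compactness:}
By Step 1, each $\varphi\in Z$ satisfies $\varphi T_y=T_{\varphi y}$ for a.e.\ $y$. By Lemma~\ref{cpt}, the open neighbourhood $N=\{\varphi\in Z:\mu(\varphi K\cap K)>0\}$ of the identity is relatively compact. If $Z$ is discrete, then it is countable and $N$ is finite. Therefore $\sum_{\varphi\in Z}1_{\varphi K}\le\#N$ almost everywhere. Integrating over a fundamental domain for $f$, we get $[Z:\langle f\rangle]\,\mu(K)<\infty$.

\textsl{Step 3 -- Limits of renormalizations:}
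We have $|gf^{-n_j}y|\to\infty$ in measure, whereas $k_jy$ converges in measure. Over a block, the ratios $|f^pz|/|z|$ with $p\le p_0$ are bounded below for each $p_0$. Hence $p_j\to\infty$.

Suppose that $k_j\Rightarrow\varphi$ fails. All the maps involved preserve $m$, so after passing to a subsequence we find points $y_j$ with the following properties. The base points of $f^{-n_j}y_j$, $gf^{-n_j}y_j$ and $k_jy_j$ lie in a fixed block, $k_jy_j$ converges to some $z$, and $k_j\circ\tau_{y_j}$ stays away from $\tau_z$. However,
\[
k_j\circ\tau_{y_j}=f^{p_j}\circ g\circ\tau_{f^{-n_j}y_j},
\]
so by Lemma~\ref{incl} these curves converge to $\tau_z$ after a linear change of parameter. Their velocities at $0$ have $\omega$-product one with the stable vector of $k_jy_j$. The rescaling factors therefore tend to one, which is a contradiction. The same argument applies to $k_j^{-1}=f^{n_j}g^{-1}f^{-p_j}$, so $\varphi\in Z$.

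\textsl{Step 4 -- Existence of limits:}
Put $e(y)=d(gT_y,T_{gy})$, so that $d(k_jT_y,T_{k_jy})=e(f^{-n_j}y)$. By Lemma~\ref{ac}, Egorov's theorem and the invariance of $m$, the right-hand side tends to zero in measure. If $\inf_j\mu(k_jK\cap K)>0$, we can thus choose $y_j\in K\cap k_j^{-1}K$ at which it tends to zero, and Lemma~\ref{cpt} applies.

Finally, let $y$ be typical. Since $K$ fills more than half of $X$, Birkhoff's theorem for the flow $a_{e^t}$ on $X/a_{-1}$ gives $r_j\to\infty$ and integers $n_j,p_j$ with
\[
y_j=f^{n_j}a_{r_j}y\in K,\qquad z_j=f^{p_j}a_{r_j}gy\in K.
\]
Then $n_j\to\infty$, and $k_j=f^{p_j}gf^{-n_j}$ satisfies $d(k_jT_{y_j},T_{z_j})=e(a_{r_j}y)\to0$. We conclude again by Lemma~\ref{cpt}.
\end{proof}

\section{Symmetries whose conjugates stay near the identity}\label{sP}
For $\gamma\in\Aut(Y)$ we write $\gamma_n=f^n\gamma f^{-n}$. If all $\gamma_n$ with $n\ge0$ are near the identity, then the orbits of $x$ and $\gamma x$ are close most of the time. They could still separate during excursions from the blocks. To exclude this we work at a periodic point.

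By Katok's theorem~\cite{K1}, in the form given in~\cite[Section~2]{BCS}, there is a horseshoe homoclinically related to $m|_\Lambda$. This means that the stable and unstable manifolds of its periodic orbits have transverse intersections with $W^u(x)$ and $W^s(x)$, respectively, for a.e.\ $x\in\Lambda$. For all but finitely many periodic points of a surface horseshoe, each of the four branches meets the horseshoe~\cite{PT}. Let $p$ be such a point. Passing to an iterate, we assume that $p$ is fixed, with eigenvalues $\lambda^{-1}$ and $\lambda>1$. By the inclination lemma and ergodicity, almost every stable manifold crosses both unstable branches of $p$ transversally, and almost every unstable manifold crosses both stable branches transversally.

By Hartman's theorem~\cite{H}, there is a $C^1$ chart around $p$ in which $f(\xi,t)=(\xi/\lambda,\lambda t)$. The axes extend to parametrizations $\sigma$ of $W^s(p)$ and $\tau$ of $W^u(p)$ with $f\sigma(\xi)=\sigma(\xi/\lambda)$ and $f\tau(t)=\tau(\lambda t)$. We normalize them by $\omega(\sigma'(0),\tau'(0))=1$. Let $B^+$ be a small closed square centred at $p$, with $m(B^+)<1/2$, such that $f^{\pm1}(B^+)$ lie in the chart.

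We need two approximation properties. First, let $c_n\to c$ be $C^1$ curves defined near $0$, with $c_n(0)=\tau(t_n)$ and $t_n\to t$. Then
\begin{equation}\label{lam}
f^{-n}c_n(\lambda^{-n}\xi)\longrightarrow\sigma(L\xi),\qquad\text{where } L=\omega(c'(0),\tau'(t)).
\end{equation}
Indeed, convergence to a curve of this form is immediate in the linear chart. The value of $L$ follows by letting $n\to\infty$ in the identity $\omega(\lambda^{-n}Df^{-n}c'(0),\tau'(\lambda^{-n}t))=\omega(c'(0),\tau'(t))$. Second, Lemma~\ref{incl} for $f^{-1}$ and recurrence show that for typical $y$ there are numbers $\xi_j$ and $r_j$ with
\begin{equation}\label{approx}
\sigma(\xi_j+r_js)\longrightarrow\sigma_y(s).
\end{equation}

\begin{lemma}\label{box}
There is an open square $B\subset B^+$ centred at $p$ with the following properties.
\begin{enumerate}
\item If $k_j\in G$ and $k_j\Rightarrow\Id$, then $k_j(B\cap\Lambda)\subset B^+$ for large $j$.
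\item For all $\varphi$ in a neighbourhood of the identity in $Z$, we have $\varphi(B\cap\Lambda)\subset B^+$.
\end{enumerate}
\end{lemma}

\begin{proof}
By the choice of $p$, typical stable manifolds accumulate on the horizontal axis from both sides, and typical unstable manifolds accumulate on the vertical axis from both sides. Hence there are sets $K_1,\dots,K_4\subset Y$ of finite positive measure and a square $B$ with the following property. For all $y_i\in K_i$, the images of $[-1,1]$ under $\sigma_{y_1}$, $\sigma_{y_2}$, $\tau_{y_3}$, $\tau_{y_4}$ lie in the middle half of $B^+$, and their union contains a Jordan curve $J$ surrounding $B$.

Let $k_j\Rightarrow\Id$. Then $k_j\circ\tau_y\to\tau_y$ in measure, and $k_j\circ\sigma_y\to\sigma_y$ in measure by~\eqref{aff}. For large $j$ we can therefore choose $J$ with $k_j(J)\subset B^+$. The diffeomorphism $k_j$ maps the disc inside $J$ onto one of the two components of $M\setminus k_j(J)$. As it preserves area, this is the component contained in $B^+$. This proves the first assertion.

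If the second assertion fails, there are $\varphi_j\to\Id$ in $Z$ that violate the inclusion. Every element of $G$ sufficiently close to $\varphi_j$ violates it too. A diagonal sequence then contradicts the first assertion.
\end{proof}

\begin{theorem}\label{slide}
There is a neighbourhood $V$ of the identity in $\Aut(Y)$ with the following property. Suppose that $\gamma\in\Aut(Y)$ commutes with $a$ and $\alpha$, and that
\begin{enumerate}
\item on $\Lambda$, it agrees a.e.\ with a map $\gamma^u$ which is continuous along typical unstable manifolds;
\item $\gamma_n\in V$ and $\gamma_n(B\cap\Lambda)\subset B^+$ for all $n\ge0$.
\end{enumerate}
Then $\gamma x\in W^s(x)$ for a.e.\ $x\in\Lambda$.
\end{theorem}

\begin{proof}
Fix a transverse homoclinic point $\sigma(s_*)\ne p$ on the vertical axis of $B$. Choose $\delta>0$ such that $\sigma(\theta s_*)$ is not on the vertical axis of $B^+$ when $0<|\theta-1|\le\delta$. Next choose a compact set $K_0\subset Y$ of positive measure, lying over a block, as follows. For $y\in K_0$, the arc $\sigma_y([-1,1])$ lies in $B$, has no vertical tangent, and crosses the vertical axis at a point $\sigma_y(s(y))=\tau(t(y))$ with $|s(y)|\le1/2$. Moreover, the ratio of any two of the numbers
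\[
L(y)=\omega\big(\sigma_y'(s(y)),\tau'(t(y))\big),\qquad y\in K_0,
\]
is within $\delta$ of one. We set $V=\{k:\mu(kK_0\cap K_0)>0\}$.

Since $\gamma$ commutes with $a$ and $\alpha$, it has a version $\gamma^s$ on $\Lambda$ with $\gamma^s\circ\sigma_y=\sigma_{\gamma y}$ for typical $y$. As $B$ is open and $B^+$ is closed, the second hypothesis gives
\begin{equation}\label{cont}
f^jx\in B\quad\Longrightarrow\quad f^j\gamma^sx\in B^+
\end{equation}
for all $j\ge0$ and \emph{every} point $x$ of a typical stable manifold.

\textsl{Step 1 -- An affine map of $W^s(p)$:}
Choose typical points $y_n\in K_0$ with $z_n=\gamma_ny_n\in K_0$, and put
\[
c_n(\xi)=f^{-n}\sigma_{y_n}\big(s(y_n)+\lambda^{-n}\xi/L(y_n)\big).
\]
Then
\[
\gamma^sc_n(\xi)=f^{-n}\sigma_{z_n}\big(s(y_n)+\lambda^{-n}\xi/L(y_n)\big).
\]
The points $f^jc_n(0)$ with $0\le j\le n$ lie on the vertical axis of $B$. By~\eqref{cont}, the point $\sigma_{z_n}(s(y_n))$ and its first $n$ backward iterates lie in $B^+$. Its horizontal coordinate is therefore $O(\lambda^{-n})$, and so $s(y_n)-s(z_n)=O(\lambda^{-n})$. By~\eqref{lam}, along a subsequence,
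\begin{equation}\label{limit}
c_n(\xi)\longrightarrow\sigma(\xi)\qquad\text{and}\qquad\gamma^sc_n(\xi)\longrightarrow\sigma(\theta\xi+b),
\end{equation}
with $b\in\R$ and $|\theta-1|\le\delta$.

\textsl{Step 2 -- The affine map is a translation:}
By~\eqref{cont} and~\eqref{limit}, if $f^j\sigma(\xi)\in B$ then $f^j\sigma(\theta\xi+b)\in B^+$. Apply this with $\xi=\lambda^ns_*$ and $0\le j\le n$. We find that $\sigma(\theta s_*+\lambda^{-n}b)$ and its first $n$ backward iterates lie in $B^+$. Letting $n\to\infty$, we see that $\sigma(\theta s_*)$ lies on the vertical axis of $B^+$. Hence $\theta=1$.

The maps $\gamma^s$ and $\gamma^u$ agree at almost every point of each $c_n$. By Lemma~\ref{sard} for $f^{-1}$, they agree at every point where a typical unstable manifold $W$ meets one of the curves $c_n$. A transverse crossing of $W$ with $\sigma$ is a limit, within $W$, of crossings with the curves $c_n$. So~\eqref{limit} yields
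\begin{equation}\label{cross}
\gamma^u(\sigma(\xi))=\sigma(\xi+b)\quad\text{whenever $\sigma$ crosses $W$ transversally at $\sigma(\xi)$.}
\end{equation}

\textsl{Step 3 -- Homoclinic invariants:}
Let $\sigma(s)=\tau(t)$ be a transverse homoclinic point, and let $L=\omega(\sigma'(s),\tau'(t))$ be its homoclinic invariant in the sense of Lazutkin. We claim that $Lb=b$. By~\eqref{lam},
\[
\sigma(\lambda^ns+\xi)=f^{-n}\sigma(s+\lambda^{-n}\xi)\longrightarrow\sigma(L\xi).
\]
Let a typical unstable manifold $W$ cross $\sigma$ transversally at $\sigma(\zeta)$. Then it has transverse crossings $\sigma(\lambda^ns+\zeta_n)$ with $\zeta_n\to\zeta/L$, and these converge to $\sigma(\zeta)$ within $W$. By~\eqref{cross} and the continuity of $\gamma^u$,
\[
\sigma(\zeta+b)=\lim_{n\to\infty}\sigma(\lambda^ns+\zeta_n+b)=\sigma(\zeta+Lb).
\]
Since $\sigma$ is injective, the claim follows.

\textsl{Step 4 -- Passage to typical points:}
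Let $y=(x,v)$ be typical. After a small change of $\xi_j$ in~\eqref{approx}, we may assume that $\sigma$ crosses $W^u_\loc(x)$ transversally at $\sigma(\xi_j)$. By~\eqref{cross},
\[
\gamma x=\lim_{j\to\infty}\sigma(\xi_j+b).
\]
If $b=0$, this gives $\gamma x=x$. If $b\ne0$, then by Step 3 all transverse homoclinic points have invariant one. Choose a transverse crossing $\sigma_y(s_0)=\tau(t_0)$. It is a limit of transverse homoclinic points $\sigma(\xi_j+r_js_j)=\tau(t_j)$ with $s_j\to s_0$ and $t_j\to t_0$. Therefore
\[
r_j=\omega\big(r_j\sigma'(\xi_j+r_js_j),\tau'(t_j)\big)\longrightarrow\omega\big(\sigma_y'(s_0),\tau'(t_0)\big)=:r\ne0.
\]
By~\eqref{approx}, we conclude that $\gamma x=\sigma_y(b/r)\in W^s(x)$.
\end{proof}

A nontrivial map as in Theorem~\ref{slide} can exist only in a very special situation.

\begin{lemma}\label{flat}
Suppose that $\gamma\in\Aut(Y)\setminus\{\Id\}$ commutes with $a$ and $\alpha$, and that $\gamma x\in W^s(x)$ a.e. Then there is a measurable vector field $w(x)\in E^s(x)\setminus\{0\}$ whose graph is invariant under $\alpha$ and $\beta$. The induced flows $S$ and $U$ on $\Lambda$ preserve $m$, and for some constant $\kappa$ with $0<|\kappa|<1$,
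\[
\gamma=S_1,\qquad fS_sf^{-1}=S_{\kappa s},\qquad fU_tf^{-1}=U_{t/\kappa}.
\]
\end{lemma}

\begin{proof}
The map $\gamma$ acts affinely on each typical stable manifold. If its slope were different from one, its fixed point would be a measurable choice of a point on the manifold. As in Lemma~\ref{sard}, this contradicts (P4). So $\gamma$ is the translation by a vector field $w$ whose graph is $\alpha$-invariant. By (P4), $w\ne0$ a.e.\ and $Df\,w=\kappa\,w\circ f$ for a constant $\kappa$. Recurrence gives $|\kappa|<1$.

Put $F(x,v)=w(x)/v$ and $H_t=(F\circ\beta_t)/F$. The function $H_t$ is $f$-invariant, so it is defined on $X$. By~\eqref{rel}, $H_t\circ a_r=H_{t/r}$. Hence its distribution on $X$ is the same for all $t\ne0$. Since $H_t\to1$ in measure as $t\to0$, we get $H_t=1$. Thus the graph of $w$ is $\beta$-invariant. The remaining assertions follow from (P2).
\end{proof}

\section{Rigidity of the Oseledets splitting}\label{sM}
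We can now prove the main theorem.

\begin{theorem}\label{main}
Let $\Lambda$ be a component of $f\in\Diff$, and let $k\ge1$ satisfy $f^k(\Lambda)=\Lambda$. Then one of the following holds.
\begin{enumerate}
\item The cyclic group generated by $f^k$ has finite index in $G(f,\Lambda)$.
\item The surface $M$ is a torus, and there is an isomorphism between $\Lambda$ with normalized area and $\T^2$ with Haar measure that conjugates $G(f,\Lambda)$ to a metabelian group of affine maps. This group contains infinitely many translations, and $f^k$ corresponds to a hyperbolic element.
\end{enumerate}
In both cases, $G(f,\Lambda)$ also preserves $E^u_f$.
\end{theorem}

\begin{proof}
The conclusions are unaffected if $f$ is replaced by a positive iterate, so we keep the assumptions of the previous sections. Steps 1 and 2 treat the case in which $Z$ is discrete. Steps 3 to 5 treat the other case.

\textsl{Step 1 -- A homomorphism from $G$ to $Z$:}
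Assume that $Z$ is discrete. By Theorem~\ref{group}, after passing to an iterate we may assume that $\langle f\rangle$ is normal in $Z$. An element $\varphi\in Z$ multiplies $|y|$ by a measurable function of the base point. So $|\varphi f^n\varphi^{-1}y|\to0$ in measure as $n\to\infty$, which excludes $\varphi f\varphi^{-1}=f^{-1}$. Hence $f$ is central in $Z$. We choose $K$ and $V$ for this iterate.

Let $g\in G$, and let $\varphi\in Z$ be a limit of a sequence $f^{p_j}gf^{-n_j}$ with $n_j\to\infty$. The map $\varphi$ induces an automorphism of $X$, and $K$ fills more than half of $X$. Multiplying $\varphi$ by a power of $f$, we may therefore assume that $\mu(\varphi K\cap K)>0$. Choose a closed neighbourhood $N'$ of $\varphi$ in $\Aut(Y)$ such that $N'\cap Z=\{\varphi\}$ and $\inf_{\psi\in N'}\mu(\psi K\cap K)>0$. Choose a neighbourhood $N\subset N'$ of $\varphi$ with $fNf^{-1}\subset N'$.

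By Theorem~\ref{group}, every sequence $f^{p}gf^{-n}$ in $N'$ with $n\to\infty$ converges to $\varphi$. So there is $n_0$ such that $f^pgf^{-n}\in N'$ and $n\ge n_0$ imply $f^pgf^{-n}\in N$. Start with one element $f^pgf^{-n}\in N$ with $n\ge n_0$. By induction, $f^{p+j}gf^{-n-j}\in N$ for all $j\ge0$, and hence this sequence converges to $\varphi$. It follows that
\[
\rho(g)=\lim_{n\to\infty}f^ngf^{-n}\in Z
\]
exists for every $g\in G$. The map $\rho\colon G\to Z$ is a homomorphism, and $\rho(f)=f$.

\textsl{Step 2 -- The homomorphism is injective:}
Suppose that $\gamma\in\ker\rho$ and $\gamma\ne\Id$. By Theorem~\ref{group}, $\gamma_n\Rightarrow\Id$. By Lemma~\ref{box}, after replacing $\gamma$ by some $\gamma_n$ we can apply Theorem~\ref{slide}. Lemma~\ref{flat} then provides $w$, $S$ and $U$, with $\gamma_n=S_{\kappa^n}$. We show that $\gamma$ preserves $E^u$.

Take a block $P$ on which $w$ is continuous, and let $\epsilon=\kappa^n$ with $n$ large. Let $x$ be a typical point with $x,S_\epsilon x\in P$, and let $t>0$ be small and typical with $U_tx\in P$. Then $W^s_\loc(U_tx)$ meets $W^u_\loc(S_\epsilon x)$ at a point $S_{\epsilon'}U_tx$, where $\epsilon'$ has the sign of $\epsilon$. The four local manifolds bound a small disc. Its stable sides $J=S_{[0,\epsilon]}x$ and $J'=S_{[0,\epsilon']}U_tx$ have $S$-lengths $|\epsilon|$ and $|\epsilon'|$.

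By Lemmas~\ref{lip} and~\ref{sard} for $f^{-1}$, the forward $U$-orbit of almost every point of $J$ enters the disc, eventually leaves it, and meets $J\cup J'$ only at typical points. It cannot leave through an unstable side. It cannot leave through $J$ either, because $\omega(w,w^*)=1$ forces all its crossings with $J$ to have the same direction. So it leaves through $J'$. This defines an injective holonomy from almost all of $J$ into $J'$. By~\eqref{jac} for $f^{-1}$, its Jacobian in the $S$-parameters is one. Hence $|\epsilon|\le|\epsilon'|$, and by symmetry $\epsilon=\epsilon'$.

We have shown that $\gamma_nU_tx\in W^u_\loc(\gamma_nx)$ for a set of $t$ accumulating at $0$. As $\gamma_n$ is differentiable, $D\gamma_nE^u(x)=E^u(\gamma_nx)$ for a.e.\ $x\in P\cap\gamma_n^{-1}P$. Conjugating back by $f^n$, we see that $\gamma$ preserves $E^u$ outside a set of area at most $2m(\Lambda\setminus P)$. Since $P$ can be arbitrarily large, $\gamma$ preserves $E^u$ almost everywhere. By~\eqref{aff} for $f^{-1}$, we get $\gamma\circ\tau_y=\tau_{\gamma y}$, and so $\gamma\in Z$. But then $\gamma=\gamma_n\to\Id$, which is a contradiction.

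Thus $\rho$ is injective, and $[G:\langle f\rangle]\le[Z:\langle f\rangle]<\infty$. This is the first alternative. It implies that $G$ normalizes the group generated by some iterate of $f$, and hence that $G$ preserves $E^u$.

\textsl{Step 3 -- A transitive action of $\R^2$:}
Assume now that $Z$ is not discrete. Let $N$ be a compact neighbourhood of the identity in $Z$. We take it inside the neighbourhood of Lemma~\ref{box}, and inside the neighbourhoods given by Theorem~\ref{slide} for $f$ and for $f^{-1}$. Here the spaces $Y$ for $f$ and $f^{-1}$ are identified by $v\mapsto v^*$.

We claim that some $\gamma\in Z\setminus\{\Id\}$ satisfies $\gamma_n\in N$ either for all $n\ge0$ or for all $n\le0$. Take elements $\varphi^{(j)}\ne\Id$ of $N$ that tend to the identity. If all forward conjugates of one of them remain in $N$, we are done. Otherwise, let $n_j+1$ be the first positive time at which the conjugate of $\varphi^{(j)}$ leaves $N$. Then $n_j\to\infty$. Any limit point $\gamma$ of $f^{n_j}\varphi^{(j)}f^{-n_j}$ satisfies $\gamma_n\in N$ for $n\le0$. It is nontrivial, since $\gamma_1$ is not in the interior of $N$. This proves the claim.

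Elements of $Z$ commute with $a$, $\alpha$ and $\beta$, so Theorem~\ref{slide} and Lemma~\ref{flat} apply to $\gamma$, for $f$ or for $f^{-1}$. We obtain the flows $S$ and $U$, and $\gamma$ is the time-one map of one of them, say of $S$. The maps $\gamma_n=S_{\kappa^n}$ commute with $\beta$, and hence with $U$. The set of $s$ for which $S_s$ commutes with $U$ is a closed subgroup of $\R$, so it is all of $\R$.

Thus $S$ and $U$ generate a measure-preserving action of $\R^2$. A typical orbit contains the stable manifolds through almost all points of an unstable manifold, so it has full measure by Lemma~\ref{lip} and (P4). Hence there is an equivariant isomorphism $\pi\colon\R^2/H\to\Lambda$, where $H$ is a closed cocompact subgroup. It conjugates $f$ to an affine map with linear part $A=\operatorname{diag}(\kappa,1/\kappa)$. The identity component of $H$ is $A$-invariant, and it contains neither axis because $S$ and $U$ act freely. So $H$ is a lattice, and $A$ is a hyperbolic automorphism of the torus $\T^2=\R^2/H$.

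\textsl{Step 4 -- The action of $G$ is affine:}
Let $g\in G$. By~\eqref{aff} and (P4), $Dg\,w=c\,w\circ g$ for a constant $c$. Hence $gS_sg^{-1}=S_{cs}$. The eigenfunctions of the irrational linear flow $S$ are exactly the multiples of characters. So $g$ sends characters to multiples of characters, and is therefore affine.

The linear part $A_g$ of $g$ preserves the lattice and the stable line of $A$. The matrix $A_gA-AA_g$ is integral in a basis of $H$ and vanishes on an irrational line, so it is zero. Thus $g$ preserves the unstable lines, and hence $E^u$. The centralizer of $A$ in $GL(2,\Z)$ is abelian and contains $\langle A\rangle$ with finite index. Consequently $G$ is metabelian, and either $\langle f\rangle$ has finite index in $G$ or $G$ contains infinitely many translations. It remains to show that $M$ is a torus in the latter case.

\textsl{Step 5 -- The surface is a torus:}
On almost every horizontal or vertical line of $\T^2$, the map $\pi$ agrees a.e.\ with an affine parametrization of a stable or unstable manifold. We use these continuous versions. By Lemma~\ref{sard}, for almost every pair formed by a horizontal and a vertical line, the two manifolds meet only at typical points. Their intersections therefore correspond exactly to those of the lines, and they are transverse and positively oriented. So $\pi$ embeds any typical finite union of horizontal and vertical segments in $M$, preserving the cyclic order of the edges at each vertex. In particular, for a typical rectangle $R$, the curve $\pi(\partial R)$ is simple and has a distinguished inner side.

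Let $\mathfrak g$ be the genus of $M$. Fix distinct translations $g_1,\dots,g_l\in G$ with $l>3\mathfrak g$, and let $R$ be a typical rectangle so small that its translates by the $g_i$ are disjoint. Cut $M$ along the $l$ disjoint curves $g_i\pi(\partial R)$. Their outer sides all lie in one piece, since in $\T^2$ they can be joined by typical horizontal and vertical segments that avoid the rectangles. There are at least $l-\mathfrak g$ other pieces, with at most $l$ boundary curves in total. At least $l-2\mathfrak g$ of these pieces have a single boundary curve, and at most $\mathfrak g$ have positive genus. Hence one of the curves $g_i\pi(\partial R)$ bounds a disc on its inner side. Since $g_i$ is an orientation-preserving homeomorphism of $M$, so does $\pi(\partial R)$.

Finally, take a long horizontal and a long vertical segment on typical lines, each ending on the other. They form a connected graph that cuts $\T^2$ into small rectangles. The image of the boundary of each rectangle bounds a disc on its inner side. This disc contains no other part of the embedded graph, since the graph is connected and no edge leaves the boundary on the inner side. So these discs are the complementary components of the graph in $M$. We obtain cell decompositions of $M$ and $\T^2$ with the same numbers of vertices, edges and faces. Hence $M$ has Euler characteristic zero.
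\end{proof}

Combining Theorem~\ref{main} with Lemma~\ref{leaves}, we obtain the statement for two maps.

\begin{theorem}\label{two}
Assume that $M$ is not a torus. Let $\Lambda$ and $\Lambda'$ be components of $f,h\in\Diff$ with $m(\Lambda\cap\Lambda')>0$. If $E^s_f=E^s_h$ a.e.\ on $\Lambda\cap\Lambda'$, then $\Lambda=\Lambda'$, and $f^i=h^j$ on $\Lambda$ for some $i,j\ge1$.
\end{theorem}

\begin{proof}
By Lemma~\ref{leaves}, $\Lambda=\Lambda'$, so an iterate of $h$ belongs to $G(f,\Lambda)$. By Theorem~\ref{main}, $h^j=f^i$ on $\Lambda$ for some $j\ge1$ and $i\in\Z$. Both $f$ and $h$ contract $E^s_f$, so $i\ge1$.
\end{proof}

\section{Groups of diffeomorphisms and random compositions}\label{sA}
We first prove the Tits alternative. The idea of producing free subgroups from transverse invariant manifolds comes from~\cite{HX}. Theorem~\ref{main} handles the case in which transversality fails.

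\begin{theorem}\label{tits}
Let $\Gamma\subset\Diff$ be a group with no nonabelian free subgroup, and let $\Lambda$ be a component of some $f\in\Gamma$. Then a subgroup of finite index in $\Gamma$ preserves $\Lambda$, and either it acts on $\Lambda$ as an infinite cyclic group, or $M$ is a torus and it acts on $\Lambda$ as a metabelian group measurably conjugate to a group of affine maps of $\T^2$.

In particular, suppose that a subgroup of $\Diff$ contains an element which is ergodic and has positive entropy with respect to $m$. Then it contains a nonabelian free group or is virtually metabelian. If $M$ is not a torus, it contains a nonabelian free group or is virtually abelian.
\end{theorem}

\begin{proof}
Let $g\in\Gamma$ satisfy $m(\Lambda\cap g\Lambda)>0$, and put $h=gfg^{-1}$. Passing to an iterate of $f$, we take the fixed point $p$ of Section~\ref{sP} and put $q=gp$.

Suppose that each of $E^s_f,E^u_f$ differs from each of $E^s_h,E^u_h$ on a subset of $\Lambda\cap g\Lambda$ of positive area. By~\eqref{approx} and its analogues, both invariant manifolds of $p$ for $f$ cross both invariant manifolds of $q$ for $h$ transversally. Choose compact arcs $I^s,I^u$ of the former and $J^s,J^u$ of the latter that contain these crossings in their interiors. Let $\mathcal I$ be a small $C^1$ neighbourhood of $\{I^s,I^u\}$, and let $\mathcal J$ be a small $C^1$ neighbourhood of $\{J^s,J^u\}$. By transversality, no arc of $\mathcal I$ is contained in $J^s$.

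By the inclination lemma there is $n_0$ such that, for $|n|\ge n_0$, the $f^n$-image of each arc in $\mathcal J$ contains an arc in $\mathcal I$, and the $h^n$-image of each arc in $\mathcal I$ contains an arc in $\mathcal J$. A nontrivial reduced word in $f^{n_0}$ and $h^{n_0}$ is conjugate to one that begins and ends with a power of $f^{n_0}$. The image of $J^s$ under such a word contains an arc of $\mathcal I$, so the word is not the identity. Thus $f^{n_0}$ and $h^{n_0}$ generate a free group, contrary to the hypothesis.

Hence one of $E^s_f,E^u_f$ agrees with one of $E^s_h,E^u_h$ a.e.\ on $\Lambda\cap g\Lambda$. By Lemma~\ref{leaves}, $g\Lambda=\Lambda$. By Theorem~\ref{main} for $f$ or $f^{-1}$, the map $h$ preserves both $E^s_f$ and $E^u_f$. The only measurable $h$-invariant line fields on $\Lambda$ are $E^s_h$ and $E^u_h$. So $g$ either preserves or exchanges $E^s_f$ and $E^u_f$.

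We have shown that the sets $g\Lambda$, $g\in\Gamma$, are pairwise equal or disjoint. They have the same positive area, so there are finitely many. A subgroup of index at most two in the stabilizer of $\Lambda$ acts through $G(f,\Lambda)$, and the first assertion follows from Theorem~\ref{main}.

If $f$ is ergodic, the finitely many sets $g\Lambda$ cover $M$. A subgroup of finite index in $\Gamma$ then embeds in a finite product of cyclic groups or, on the torus, of metabelian groups. This proves the second assertion.
\end{proof}

Now let $\nu$ be a Borel probability measure on $\Diff$ with
\[
\int\big(\log^+\lVert f\rVert_{C^2}+\log^+\lVert f^{-1}\rVert_{C^2}\big)\,d\nu(f)<\infty,
\]
and let $\Gamma_\nu$ be the group generated by its support. Let $\Omega\subset M$ be an invariant set of positive area on which $\Gamma_\nu$ acts ergodically. Consider the compositions $f_{n-1}\circ\dots\circ f_0$ of independent maps with law $\nu$, and assume that their Lyapunov exponents on $\Omega$ are nonzero. The stable direction at $x$ is then a function of $x$ and of the sequence $(f_n)$. Following~\cite{BRH}, we call it \emph{non-random} if it is given almost surely by a measurable line field $E(x)$ that is invariant under $\nu$-a.e.\ map.

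\begin{theorem}\label{random}
If the stable direction is non-random, then $\Gamma_\nu$ acts on $\Omega$ through a virtually metabelian group. If $M$ is not a torus, this group is virtually abelian.
\end{theorem}

\begin{proof}
The elements of $\Diff$ that preserve $\Omega$ and $E$ form a closed subgroup, so this subgroup contains $\Gamma_\nu$. The exponent of the random compositions along $E$ is negative. Hence $\int_\Omega\log\lVert Df|_E\rVert\,dm<0$ for some $f\in\Gamma_\nu$. By Birkhoff's theorem, $f$ has a component $\Lambda\subset\Omega$ on which $E=E^s_f$.

For each $g\in\Gamma_\nu$, the set $g\Lambda$ is a component of $gfg^{-1}$ with stable direction $E$. By Lemma~\ref{leaves}, these sets are pairwise equal or disjoint. So there are finitely many of them, and by ergodicity they cover $\Omega$. The subgroup that preserves each of them has finite index, and it acts on $\Omega$ through a finite product of groups isomorphic to $G(f,\Lambda)$. The conclusion follows from Theorem~\ref{main}.
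\end{proof}

\end{document}
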